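\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cS}{\mathcal S}

\title[$L^1$-Poincar\'e inequalities for log-concave polynomials]
{Dimension-Free $L^1$-Poincar\'e Inequalities for Matroids and Log-Concave Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every measure with a homogeneous log-concave generating polynomial satisfies a robust form of Talagrand's isoperimetric inequality at each exponent above $1/2$, with a constant depending only on the exponent.
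At the critical exponent $1/2$, the inequality holds up to a power of the iterated logarithm of the rank.
This gives dimension-free $L^1$-Poincar\'e inequalities with an $\ell^q$-gradient, for all $q<2$, on the bases of every matroid and for every random-cluster measure with cluster weight at most one.
No curvature bound, weak-dependence condition or lower bound on the marginals is assumed.

The proof is an induction on the rank, carried out at an extremal external field.
Its main ingredient is a potential that combines a compactly supported Gaussian profile with the influences of the elements.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
On the Hamming cube, the spectral gap bounds the variance of a Boolean function by its mean sensitivity.
Talagrand~\cite{Tal} proved that the square root of the sensitivity already suffices.
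Thus a set cannot concentrate its boundary on very few, very sensitive points.
The functional counterpart is the dimension-free $L^1$-Poincar\'e inequality with an $\ell^q$-gradient, $1\le q\le2$; see~\cite{Bob,BG,BELP,KP} for refinements on product spaces.

Han and Wang~\cite{HW} recently obtained sharp forms of these inequalities on cubes and Poisson spaces, and of the pseudo-Poincar\'e inequality on abelian Cayley graphs.
Their argument differentiates an explicit heat kernel built from independent coordinates.
Without such a formula, the standard route is a curvature bound.
Klartag, Kozma, Ralli and Tetali~\cite{KKRT} take this route on graphs, and Chen, Chen and Zhang~\cite{CCZ} use it to prove Talagrand's inequality under a Dobrushin-type condition with bounded marginals.

We consider a class of strongly dependent measures.
Let $\mu$ be a probability measure on the $k$-element subsets of a finite set $E$.
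We call $\mu$ \emph{log-concave of rank $k$} if the polynomial
\[
g_\mu(u)=\sum_x\mu(x)\prod_{i\in x}u_i
\]
is log-concave on $(0,\infty)^E$.
These are the homogeneous strongly log-concave, or Lorentzian, measures~\cite{AOV,BH}.
They include the uniform measure on the bases of any matroid, all homogeneous strongly Rayleigh measures, and all finite product measures.

Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV} proved a spectral gap bound for this class, and Cryan, Guo and Mousa~\cite{CGM} proved a modified logarithmic Sobolev inequality; see also~\cite{AJKPV,Erc}.
The spectral gap gives the mean-sensitivity bound, and hence the case $q=1$.
We know of no published dimension-free bound for general matroids at any smaller power of the sensitivity, or at any $q>1$.
The basis exchange walk can have negative Ollivier curvature~\cite{Det}.

A \emph{coloring} is a function $f$ with values in $\{0,1\}$, defined on the subsets of $E$ of sizes $k$ and $k-1$.
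An element $i\in x$ is \emph{pivotal} for the $k$-set $x$ if $f(x\setminus i)\ne f(x)$.
Let $h_f(x)$ be the number of pivotal elements.
The values of $f$ on $(k-1)$-sets are arbitrary.
They decide which side of the boundary pays for each exchange, as the edge colorings do in the robust inequality of Khot, Minzer and Safra~\cite{KMS}.

\begin{theorem}[Robust isoperimetry]\label{thm:main}
There is an absolute constant $C$ such that, for every log-concave measure $\mu$, every coloring $f$ and every $0<\eps\le1/4$,
\[
\Var_\mu(f)\le \mathsf C(\eps)\,\E_\mu h_f^{1/2+\eps},
\qquad
\mathsf C(\eps):=C\log^{61}(1/\eps).
\]
In particular, in rank $k$,
\[
\Var_\mu(f)\lesssim(\log\log(k+2))^{61}\,\E_\mu\sqrt{h_f}.
\]
\end{theorem}

The majority function on the cube shows that no exponent below $1/2$ is possible.
We do not prove the critical case with an absolute constant, and we do not know whether the iterated logarithm is necessary.
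The power $61$ is not optimized.

\medskip
\noindent\textbf{Log-concave measures.}
For a real function $f$ on the sets of sizes $k$ and $k-1$, put
\[
|\nabla f|_q(x):=\Big(\sum_{i\in x}|f(x)-f(x\setminus i)|^q\Big)^{1/q}.
\]
A natural choice for $f(x\setminus i)$ is the conditional mean of $f$ over the $k$-sets containing $x\setminus i$.
On the cube this gives the usual discrete gradient.

\begin{theorem}[Log-concave measures, Corollary~\ref{cor:poincare}]
For each $1\le q<2$ there is a constant $C_q$, depending only on $q$, such that
\[
\|f-\mu(f)\|_{L^1(\mu)}\le C_q\,\E_\mu|\nabla f|_q
\]
for all log-concave $\mu$ and all real $f$.
\end{theorem}

The inequality fails for $q>2$, already on the cube.
We also obtain its pseudo-Poincar\'e form, and its dual form as a pointwise bound for flows with prescribed divergence.

\medskip
\noindent\textbf{Matroids.}
The Mihail--Vazirani conjecture for matroids, proved in~\cite{ALOV}, says that the bases-exchange graph has edge expansion at least one.
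Up to a constant, the boundary degree in this statement can be replaced by almost its square root.

\begin{theorem}[Matroids, Corollary~\ref{cor:matroids}]
Let $A$ contain at most half of the bases of a matroid, and let $\deg_A(x)$ count the bases outside $A$ that differ from $x$ by one exchange. Then
\[
\sum_{x\in A}\deg_A(x)^{1/2+\eps}\ge\frac{|A|}{2\mathsf C(\eps)},
\qquad 0<\eps\le\tfrac14 .
\]
\end{theorem}

\medskip
\noindent\textbf{Random-cluster measures.}
Given a matroid on $E$ with rank function $\operatorname{rk}$, and weights $\mathfrak q,u_e>0$, the random-cluster measure on the subsets of $E$ is
\[
\phi(\omega)\propto\mathfrak q^{-\operatorname{rk}(\omega)}\prod_{e\in\omega}u_e .
\]
For a graphic matroid this is the Fortuin--Kasteleyn model.

\begin{theorem}[Random-cluster measures, Corollary~\ref{cor:fk}]
For $0<\mathfrak q\le1$, $1\le q<2$ and $f:2^E\to\mathbb R$,
\[
\|f-\phi(f)\|_{L^1(\phi)}
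\le C_q\,\E_\phi\Big(\sum_{e\in\omega}|f(\omega)-f(\omega\setminus e)|^q\Big)^{1/q}.
\]
The same holds for weighted independent sets of a matroid, and in particular for random forests.
\end{theorem}

The constant does not depend on the graph, the edge weights or $\mathfrak q$.
The inequality therefore holds at critical parameters as well.

\subsection{Proof Strategies}
This subsection is an informal outline.
We prove $V(\mu)\lesssim\E_\mu\omega(h_f)$ by induction on the rank, where $\omega(h)\approx h^{1/2+\eps}$ and the potential $V$ dominates the variance.
As in Gurvits's capacity method~\cite{Gur}, we first optimize over external fields and then condition on an element.

At the worst field, the two sides have the same logarithmic derivatives.
Conditioning on $i\in x$ removes one pivotal element whenever $i$ is pivotal, and this lowers the right-hand side.
If the inequality first fails in rank $k$, then \emph{every} element must lower the potential at least as much.
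We obtain a contradiction by summing these comparisons with suitable weights.

Two examples constrain the weights.
For majority, the relative decreases of the right-hand side add up to about $1/2$.
For a dictator they add up to $1$.
So elements of small influence need weight $2$, and elements of large influence need weight $1$.

Write $M=\mu(f)$, and let $B$ be a concave profile close to the Gaussian isoperimetric function of~\cite{Bob,BL}.
Let $X$ and $Y$ be the total influences of the two kinds of elements, measured by the Bregman divergence of $B$ and divided by $B(M)$.
Our potential is roughly
\[
V=B(M)(1+2X+Y).
\]
It is built so that, with the weights above, the main correlation term is a value of the Hessian form of $\log g_\mu$, and so has a sign.
For the Gaussian profile, the difference between $V$ and its weighted decrease is then at least about
\[
B(M)\big((1-2X-Y)^2+Y(1-Y)\big)\ge0 .
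\]

This expression vanishes in both examples, so the error terms require care.
Near majority, we let the weights vary continuously, which produces a gain of the same form as the errors.
Near a dictator, we also optimize over the threshold separating small from large influences.
Finally, the base case of the induction needs a profile of bounded slope.
We use a compactly supported approximation of the Gaussian with slope of order $\sqrt{\log(1/\eps)}$, and the excess $\eps$ in the exponent pays for the approximation.

\subsection{Organization of the paper}
Section~\ref{sec:measures} collects the properties of log-concave measures that we use.
Section~\ref{sec:profile} constructs the profile.
Section~\ref{sec:fields} defines the potential and extracts an extremal measure from a supposed counterexample.
Section~\ref{sec:iso} shows that no such measure exists, which proves Theorem~\ref{thm:main}.
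Section~\ref{sec:poincare} derives the remaining results.

The letters $c,C$ denote positive absolute constants that may change from line to line, as do the constants implicit in $O(\cdot)$.

\section{Log-concave measures}\label{sec:measures}

\subsection{Fields and links}
Let $\nu$ be log-concave of rank $k$.
Multiplying $\nu(x)$ by $e^{t\mathbf 1_{i\in x}}$ and normalizing rescales one variable of $g_\nu$, so it preserves log-concavity.
Limits of log-concave measures are log-concave.
If $i$ has positive probability, the \emph{link} $\nu^i$ is the law of $x\setminus i$ given $i\in x$.
Letting $t\to\infty$ shows that it is log-concave of rank $k-1$.
On the link, a function $f$ is always replaced by $y\mapsto f(y\cup i)$.

The down-up walk removes a uniform element of $x$ and resamples $x$ given the rest.
By~\cite[Theorem~1.1]{ALOV}, its spectral gap is at least $1/k$.
Conditional means minimize the mean square error, so every coloring satisfies
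\begin{equation}\label{eq:gap}
\Var_\nu(f)\le\E_\nu h_f .
\end{equation}

Discard the elements of probability zero.
Put $p_i=\nu(i\in x)$ and $p_{ij}=\nu(i,j\in x)$ for $i\ne j$, and put $p_{ii}=0$.
Inner products and norms of vectors indexed by $E$ are taken with the weights $p_i$; thus $\langle a,b\rangle=\sum_ip_ia_ib_i$.
Define
\[
K_{ij}=1-\frac{p_{ij}}{p_ip_j},
\qquad
(Ka)_i=\sum_jp_jK_{ij}a_j .
\]

\begin{lemma}\label{lem:K}
We have $0\le K\le\mathrm{Id}$, and for every vector $a$,
\[
\max\{\|Ka\|_2^2,\|Ka\|_\infty^2\}\le\langle a,Ka\rangle\le\min\{\|a\|_2^2,\|a\|_1^2\}.
\]
\end{lemma}

\begin{proof}
The matrix $(p_ip_jK_{ij})$ equals $-\nabla^2\log g_\nu(\mathbf 1)$.
So $(K_{ij})$ is positive semidefinite with unit diagonal, that is, a Gram matrix of unit vectors.
This gives $K\ge0$ and the bounds involving $\|\cdot\|_\infty$ and $\|\cdot\|_1$.
The others follow from $\|a\|_2^2-\langle a,Ka\rangle=\Var_\nu(\sum_{i\in x}a_i)\ge0$.
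\end{proof}

\subsection{Influences}
For $f$ with values in $[0,1]$, write
\[
M=\E_\nu f,\qquad F_i=\E_\nu[f\mid i\in x],\qquad F_{ij}=\E_\nu[f\mid i,j\in x],\qquad\beta_i=F_i-M .
\]
Since $|x|=k$, we have $\sum_ip_i=k$ and $\sum_ip_i\beta_i=0$.
For a function $\psi$, let
\[
D^\psi(M,F)=\psi(M)+\psi'(M)(F-M)-\psi(F).
\]
For the variance and the entropy, the next lemma is the spectral and entropic independence of log-concave measures~\cite{ALOV,CGM,AJKPV}.
The condition on $\psi$ is that of Lata{\l}a and Oleszkiewicz~\cite{LO}.

\begin{lemma}[Total influence]\label{lem:influence}
Let $\psi\in C[0,1]$ vanish at $0$ and $1$, and suppose that $\psi''=-1/G$ with $G$ positive and concave on $(0,1)$.
If $0<M<1$, then
\[
\sum_jp_jD^\psi(M,F_j)\le\psi(M).
\]
\end{lemma}

\begin{proof}
By approximation, assume $0<f<1$.
Denote the left-hand side by $I(\nu)$, so that $\sum_ip_i\psi(F_i)=k\psi(M)-I(\nu)$.
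As $\psi\ge0$, this settles $k=1$.

The representation
\[
D^\psi(M,F)=\int_0^1\frac{(1-t)(F-M)^2}{G(M+t(F-M))}\dd t
\]
shows that $D^\psi$ is jointly convex. Hence
\[
D^\psi(F_i,F_{ij})\ge D^\psi(M,F_j)-\frac{\beta_i\beta_j}{G(M)}+(\psi'(M)-\psi'(F_j))(F_{ij}-F_j).
\]
Multiply by $p_{ij}$ and sum.
The last term vanishes after summing over $i$, and $\sum_{i,j}p_{ij}\beta_i\beta_j=-\langle\beta,K\beta\rangle\le0$.
By induction on $k$,
\[
(k-1)I(\nu)\le\sum_ip_iI(\nu^i)\le\sum_ip_i\psi(F_i)=k\psi(M)-I(\nu).\qedhere
\]
\end{proof}

\subsection{Losses}
Let $T$ be a functional of the measure.
Let $\partial_iT$ be its derivative at $t=0$ along the normalized measures $e^{t\mathbf 1_{i\in x}}\nu$.
The \emph{loss} of $T$ at $i$ is
\[
L_i(T):=T(\nu)+p_i^{-1}\partial_iT(\nu)-T(\nu^i).
\]
The operation $T\mapsto T+p_i^{-1}\partial_iT$ turns an expectation into the conditional expectation given $i\in x$.

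\begin{lemma}[Loss formula]\label{lem:loss}
Fix numbers $b_j$, and functions $B,e_j$ on $[0,1]$ that are differentiable on $(0,1)$. Let
\[
T=B(M)+\sum_jp_j\big(b_jF_j-e_j(M)\big).
\]
If $0<M<1$ and $e'=(e_j'(M))_j$, then
\[
L_i(T)=D^B(M,F_i)+b_iF_i-e_i(M)-\beta_i(Ke')_i-\sum_j\frac{p_{ij}}{p_i}D^{e_j}(M,F_i).
\]
\end{lemma}

\begin{proof}
Since $\partial_iM=p_i\beta_i$, the product rule gives
\begin{align*}
T+p_i^{-1}\partial_iT
&=B(M)+B'(M)\beta_i+b_iF_i-e_i(M)\\
&\qquad+\sum_j\frac{p_{ij}}{p_i}\big(b_jF_{ij}-e_j(M)\big)-\beta_i\sum_jp_je_j'(M).
\end{align*}
Subtract $T(\nu^i)=B(F_i)+\sum_j\frac{p_{ij}}{p_i}(b_jF_{ij}-e_j(F_i))$, and use $p_j=p_{ij}/p_i+p_jK_{ij}$ in the last sum.
\end{proof}

\section{A compactly supported profile}\label{sec:profile}

Fix $0<\eps\le1/4$ and put $\eta=c_0\eps$, where $c_0$ is a sufficiently small absolute constant.
Until the last paragraph of Section~\ref{sec:iso}, the constants $c,C$ do not depend on $c_0$.

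\subsection{The profile}
Let
\[
R=\sqrt{40\log(1/\eta)},
\qquad
\rho(z)=c_\eta\big(e^{-z^2/40}-\eta\big)_+^{20},
\]
where $c_\eta$ makes $\rho$ a probability density.
Its support is $[-R,R]$, and it tends to the standard Gaussian density as $\eta\to0$.
Let $\Phi$ be its distribution function.
For $M\in[0,1]$, define $z=z(M)\in[-R,R]$ by $\Phi(z)=M$, and set
\[
G(M)=\rho(z),\qquad B(M)=\int_z^Rt\rho(t)\dd t .
\]
Then $B(0)=B(1)=0$, $B'=-z$ and $B''=-1/G$. Therefore
\begin{equation}\label{eq:B}
c\min\{M,1-M\}\le B(M)\le R\min\{M,1-M\}.
\end{equation}
If $z(F)=z+a$, then $D^B(M,F)=\int_0^as\rho(z+s)\dd s$.

For $|z|<R$, put
\[
W=-\log\rho,\qquad\lambda=\eta e^{z^2/40}<1,\qquad\tau=\frac BG,\qquad\Lambda=\frac R{1-\lambda}.
\]
Differentiation gives
\[
W'=\frac z{1-\lambda},\qquad W''=\frac1{1-\lambda}+\frac{z^2\lambda}{20(1-\lambda)^2}.
\]
So $W''\ge1$ increases with $|z|$, and $G$ is concave because $G''=-W''/G$. Moreover,
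\begin{equation}\label{eq:regular}
|W'|\le\Lambda,\qquad W''\le2\Lambda^2,\qquad|(\log W'')'|\le C\Lambda,\qquad|(1/\Lambda)'|\le1 .
\end{equation}
In particular, $\rho(z+t)=(1+O(\Lambda|t|))\rho(z)$ when $\Lambda|t|\le1/2$.

For the Gaussian, $\tau=W''=1$. The next lemma measures the deviation from this.

\begin{lemma}\label{lem:tau}
We have $\tau=(1-\lambda)\sigma$ with $20/21\le\sigma\le1$, and
\[
\tau W''\ge1-\eta_z,\qquad\text{where }\eta_z:=\eta\mathbf 1_{\{|z|\le2\}}.
\]
\end{lemma}

\begin{proof}
By symmetry, take $z\ge0$.
Substituting $e^{-t^2/40}-\eta=s(e^{-z^2/40}-\eta)$ in the definition of $B$ gives
\[
\sigma=20\int_0^1\frac{s^{20}}{\lambda+(1-\lambda)s}\dd s\in\Big[\frac{20}{21},1\Big],
\qquad
1-\sigma\le20\lambda\int_0^1s^{18}(1-s)\dd s=\frac\lambda{19}.
\]
Thus
\[
\tau W''=\sigma\Big(1+\frac{z^2\lambda}{20(1-\lambda)}\Big)\ge1-\frac\lambda{19}+\frac{z^2\lambda}{21}.
\]
This is at least $1$ for $|z|>2$. For $|z|\le2$, use $\lambda\le2\eta$.
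\end{proof}

\begin{lemma}[Long steps]\label{lem:long}
Let $0<\gamma\le1/R$. If $|z(F)-z(M)|\ge\gamma$, then
\[
|F-M|\ge c\gamma G(M),\qquad D^B(M,F)\ge c\gamma|F-M| .
\]
\end{lemma}

\begin{proof}
Let $I$ be the interval of length $\gamma$ that starts at $z(M)$ and points towards $z(F)$.
Put $v(u)=e^{-u^2/40}-\eta$.
If $I$ meets $[-1,1]$, then $v\asymp1$ on $I$.
Otherwise $v\ge0$ is monotone on $I$, and $|v'|$ varies there by a bounded factor.
In both cases $\rho\ge c\max_I\rho$ on the middle third of $I$.
This gives the first bound.
It also shows that a fixed fraction of the mass between $z(M)$ and $z(F)$ lies at distance at least $\gamma/3$ from $z(M)$, which gives the second.
\end{proof}

\subsection{Interaction of two steps}
For $z$, $z+s$ and $z+t$ in $(-R,R)$, define
\[
\chi(s,t)=\frac{\rho(z+s)\rho(z+t)}{\rho(z)}-\rho(z+s+t).
\]
In the next lemma, $\tau$ and $\Lambda$ are evaluated at $z$.

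\begin{lemma}[Interaction]\label{lem:chi}
We always have $st\chi(s,t)\ge0$.
Suppose that $0<\Lambda^3|t|\le c$.
\begin{enumerate}
\item If also $0<\Lambda^3|s|\le c$, then
\[
\frac{\chi(s,t)}{st}\ge\big(1-\eta_z-C\Lambda^3(|s|+|t|)\big)\frac{\rho(z)}\tau .
\]
\item If $z+a\in[-R,R]$, then
\[
\frac1t\int_0^a\chi(s,t)\dd s\ge\frac{0.85}\tau\int_0^as\rho(z+s)\dd s .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write
\[
\chi(s,t)=\frac{\rho(z+s)\rho(z+t)}{\rho(z)}(1-e^{-\Delta}),
\qquad
\Delta=\int_0^s\!\!\int_0^tW''(z+u+v)\dd v\dd u .
\]
Here $\Delta=+\infty$ if $|z+s+t|\ge R$, which requires $st>0$.
This proves the claim about the sign.

Let $\kappa(u)=W''(u)$ for $|u|\le|z|$, and $\kappa(u)=W''(z)$ otherwise.
Then $\kappa\le W''$ on $(-R,R)$, and $\log\kappa$ is $C\Lambda$-Lipschitz by~\eqref{eq:regular}. Hence
\[
|\Delta|\ge(1-C\Lambda|t|)\,|t|\,\Big|\int_0^s\kappa(z+u)\dd u\Big| ,
\]
and the right-hand side is at most $4\Lambda^3|t|$.
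Let $\varphi(u)$ be the average of $\tau\kappa$ between $z$ and $u$.
Since $|1-e^{-\Delta}|\ge|\Delta|/(1+|\Delta|)$, we obtain
\begin{equation}\label{eq:chi}
\frac{\chi(s,t)}{st}\ge(1-C\Lambda^3|t|)\,\frac{\rho(z+s)\varphi(z+s)}\tau .
\end{equation}
Assertion (1) now follows from Lemma~\ref{lem:tau}.

For (2), assume $z\le0$.
Lemma~\ref{lem:tau} gives $\tau\kappa\ge0.9$ outside $[z,|z|]$.
The function $\kappa$ is even and decreases on $[z,0]$, and $\varphi(0)=\sigma\ge0.9$.
So $\varphi(u)\ge0.9$ for $u\le0$ and for $u\ge|z|$.
If $|z|\le R/2$, then $\lambda\le\eta^{3/4}$, and $\varphi\ge\tau\ge0.9$ everywhere.

This leaves the case $|z|>R/2$ and $z+a>0$.
For $0<u<|z|$ we have $(u-z)\varphi(u)\ge0.9|z|$.
With $D=\int_z^{z+a}(u-z)\rho(u)\dd u$, it follows that
\[
\int_z^{z+a}(u-z)\varphi(u)\rho(u)\dd u\ge0.9D-\int_0^Ru\rho(u)\dd u\ge0.9D-1 .
\]
In this case $D\ge cR$, which is large.
So the integral on the left is at least $0.88D$ in every case, and~\eqref{eq:chi} gives (2).
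\end{proof}

\section{Extremal external fields}\label{sec:fields}

Let $m_0=\lceil R^2\rceil$, and let $m$ range over $m_0,2m_0,4m_0,\dots$. Put
\[
\gamma=m^{-24},\qquad\delta=m^{-27},\qquad H=m^{120}.
\]
Taking $c_0$ small makes $m_0$ larger than any prescribed absolute constant.

\subsection{The potential}
Let $r(s)=1+(1-|s|/\delta)_+$ and $b(a)=\int_0^ar(s)\dd s$.
For $M,F\in[0,1]$, define
\begin{equation}\label{eq:Pi}
\Pi(M,F)=\max_{|a|\le2R}\int_0^ar(s)\big(F-\Phi(z(M)+s)\big)\dd s .
\end{equation}
The maximum is attained at $a=z(F)-z(M)$.
Integration by parts shows that it equals $\int_0^ab(s)\rho(z(M)+s)\dd s$. Consequently,
\begin{equation}\label{eq:PiD}
D^B\le\Pi\le\min\{2D^B,\ D^B+\delta|F-M|\}.
\end{equation}
The potential of a measure $\nu$ and a coloring $f$ is
\[
V_m(\nu)=B(M)+\sum_jp_j\Pi(M,F_j).
\]
It is continuous in $\nu$, and Lemma~\ref{lem:influence} gives
\begin{equation}\label{eq:VB}
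B(M)\le V_m(\nu)\le3B(M).
\end{equation}

For the boundary term, put $\vartheta_h=1$ for $1\le h\le H$, and $\vartheta_h=\frac12+\eps+h^{-1/4}$ for $h>H$.
Define $\omega_m$ by
\[
\omega_m(1)=1,\qquad\omega_m(h-1)=\Big(1-\frac{\vartheta_h}h\Big)\omega_m(h)\quad(h\ge1).
\]
Then $\omega_m$ is increasing, $\omega_m(h)=h$ for $h\le H$, and
\begin{equation}\label{eq:omega}
\omega_m(h)\le CH^{1/2}h^{1/2+\eps},\qquad\omega_{2m}\le2^{120}\omega_m .
\end{equation}
Let $P_m(\nu)=\E_\nu\omega_m(h_f)$.
The following statement is the one we prove by induction.

\begin{proposition}\label{prop:main}
For every log-concave $\nu$, every coloring and every $m$,
\[
(1-1/m)V_m(\nu)\le6R\,P_m(\nu).
\]
\end{proposition}

By \eqref{eq:gap}, \eqref{eq:B} and \eqref{eq:VB}, we have $V_m\le6R\,\E h_f$.
So the proposition holds whenever $H\ge k$, and $V_m\le6Rk\,P_m$ in all cases.

\subsection{A minimal counterexample}
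Suppose that Proposition~\ref{prop:main} fails for a coloring $f$ on a ground set $E$, with the rank $k$ as small as possible.
The log-concave measures of rank $k$ on $E$ form a compact set.
For $\xi>0$, let
\[
\Theta_\xi=\sup_{\nu,m}\frac{(1-1/m)V_m(\nu)}{P_m(\nu)+\xi}.
\]
As $\xi\downarrow0$, this increases to a finite limit $\Theta_0>6R$.
For small $\xi$, only the finitely many $m$ with $H<k$ can compete, so the supremum is attained at some pair $(\nu,m)$.
At this pair, $P_m/(P_m+\xi)\ge\Theta_\xi/\Theta_0$.
We may therefore fix $\xi$ and a maximizing pair such that $\Theta_\xi>6R$ and
\begin{equation}\label{eq:varsigma}
\varsigma:=\frac\xi{P_m(\nu)+\xi}\le\frac\eta k\le\eta m^{-120}.
\end{equation}

From now on, all quantities refer to this pair.
We write $V=V_m(\nu)$, $P=P_m(\nu)$ and $h=h_f$.
Since $V>0$, we have $0<M<1$.
We evaluate $B,G,z,\lambda,\tau,\Lambda$ at $M$, and we set
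\[
a_j=z(F_j)-z,\qquad D_j=D^B(M,F_j),\qquad d_j=D_j/B,\qquad\Pi_j=\Pi(M,F_j).
\]
Define weights $w_j\in[1,2]$ and interactions $I_{ij}\ge0$ by
\[
w_j\beta_j=\int_0^{a_j}r(s)\rho(z+s)\dd s,
\qquad
I_{ij}=\int_0^{a_j}r(t)\int_0^{a_i}\chi(s,t)\dd s\dd t,
\]
with $w_j=2$ if $a_j=0$.
Finally, define the boundary measure $\pi$, of total mass $1-\varsigma$, together with its marginals and the gains:
\[
\pi(x)=\frac{\nu(x)\omega_m(h(x))}{P+\xi},\qquad
\pi_i=\pi(i\in x),\qquad
g_i=\int\frac{\vartheta_h}h\mathbf 1_{\{i\text{ pivotal}\}}\dd\pi .
\]

\begin{proposition}[Extremality]\label{prop:extremal}
Let $e'_j=w_j\beta_j/G$ and
\begin{equation}\label{eq:L}
L_i=D_i+\Pi_i-\beta_i(Ke')_i-\sum_j\frac{p_{ij}}{p_i}I_{ij}.
\end{equation}
Then, for every element $i$,
\begin{gather}
Vg_i\le p_iL_i\le p_i\big(3D_i+|\beta_i|\,|(Ke')_i|\big),\label{eq:gain}\\
\max\{\|Ke'\|_2,\|Ke'\|_\infty\}\le\sqrt{6\tau},\label{eq:Ke}\\
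\pi_i\le Cp_i\big(1+R|\beta_i|/B\big).\label{eq:pi}
\end{gather}
\end{proposition}

\begin{proof}
Freeze the maximizers in~\eqref{eq:Pi}.
That is, let $T$ be the functional of Lemma~\ref{lem:loss} with
\[
b_j=b(a_j),\qquad e_j(F)=\int_0^{a_j}r(s)\Phi(z(F)+s)\dd s .
\]
Then $T\le V_m$ on the tilts and links of $\nu$, with equality at $\nu$.
Direct computation gives $e_j'(M)=w_j\beta_j/G$ and $D^{e_j}(M,F_i)=I_{ij}$.
Hence $L_i(T)=L_i$.

Put $\Theta=V/(P+\xi)$.
The functional $T-\Theta(P_m+\xi)$ is nonpositive on the tilts of $\nu$ and vanishes at $\nu$.
So its derivatives vanish there, and
\begin{equation}\label{eq:first}
L_i+T(\nu^i)=\Theta\,\E_\nu[\omega_m(h)+\xi\mid i\in x].
\end{equation}
Minimality of $k$ gives $T(\nu^i)\le V_m(\nu^i)\le\Theta P_m(\nu^i)$.
In the link, the set $x\setminus i$ has $h(x)-\mathbf 1_{\{i\text{ pivotal}\}}$ pivotal elements.
The recursion for $\omega_m$ now gives the first inequality in~\eqref{eq:gain}.
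The second follows from~\eqref{eq:PiD}.

Multiply~\eqref{eq:L} by $p_iw_i$ and sum:
\begin{equation}\label{eq:sum}
\sum_ip_iw_iL_i=\sum_ip_iw_i(D_i+\Pi_i)-G\langle e',Ke'\rangle-\sum_{i,j}p_{ij}w_iI_{ij}.
\end{equation}
The left-hand side is nonnegative, and the first sum on the right is at most $6B$ by Lemma~\ref{lem:influence}.
Thus $\langle e',Ke'\rangle\le6\tau$, and Lemma~\ref{lem:K} gives~\eqref{eq:Ke}.

Finally, \eqref{eq:first}, \eqref{eq:VB} and $\tau\le1$ yield
\[
V\pi_i\le p_i\big(L_i+3B(F_i)\big)\le3p_i\big(D_i+B(F_i)+|\beta_i|\big).
\]
Since $D_i+B(F_i)=B-z\beta_i$ and $V\ge B$, this proves~\eqref{eq:pi}.
\end{proof}

\section{Robust isoperimetry}\label{sec:iso}

We keep the extremal pair of Section~\ref{sec:fields} and derive a contradiction.
Call $j$ \emph{short} if $|a_j|\le\gamma$ and \emph{long} otherwise, and let $\cS$ be the set of short elements.
Put $\zeta_j=\min\{1,|a_j|/\delta\}$ and
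\[
X=\sum_{j\in\cS}p_jd_j,\qquad Y=\sum_{j\notin\cS}p_jd_j,\qquad
Q=\sum_jp_jd_j\zeta_j,\qquad\alpha=\pi(h>H).
\]
Lemma~\ref{lem:influence} gives $Y\le Q\le X+Y\le1$.
For long $j$, Lemma~\ref{lem:long}, the bound $B\le G$, \eqref{eq:PiD} and \eqref{eq:pi} give
\begin{equation}\label{eq:longj}
|\beta_j|\le C\gamma^{-1}D_j,\qquad
\Pi_j\le(1+Cm^{-3})D_j,\qquad
\pi_j\le C\gamma^{-2}p_jd_j .
\end{equation}

\subsection{Short elements}
We first use the optimization over $m$.
It shows that the short elements carry more influence than any of our error terms.

\begin{lemma}\label{lem:short}
We have $\Lambda\le m^7$ and $X\ge cm^{-2}$.
\end{lemma}

\begin{proof}
\textbf{Step 1.}
By \eqref{eq:PiD} and \eqref{eq:longj},
\[
V_{2m}(\nu)\ge B+\sum_jp_jD_j\ge(1-X-Cm^{-3})V .
\]
Since $\omega_{2m}=\omega_m$ on $[0,H]$, \eqref{eq:omega} gives $P_{2m}(\nu)+\xi\le(1+C\alpha)(P+\xi)$.
Comparing the pairs $(\nu,m)$ and $(\nu,2m)$, we get
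\[
\Big(1+\frac1{2m}\Big)(1-X-Cm^{-3})\le1+C\alpha .
\]
Hence $\alpha+X\ge c/m$.
Next, split the pivotal elements into short and long ones:
\[
\frac\alpha2\le\int_{h>H}\vartheta_h\dd\pi\le\sum_{i\in\cS}g_i+\frac1H\sum_{i\notin\cS}\pi_i .
\]
The last term is $O(m^{-72})$ by~\eqref{eq:longj}.
Together with~\eqref{eq:gain}, this yields
\begin{equation}\label{eq:star}
\frac cm\le X+\frac1B\sum_{i\in\cS}p_i|\beta_i|\,|(Ke')_i| .
\end{equation}

\textbf{Step 2.}
Suppose that $1-\lambda\le m^{-6}$.
We show that both terms on the right of~\eqref{eq:star} are too small.
By symmetry, assume $z<0$, so that $B\ge cM$.

For $u\in(-R,z+\gamma]$ we have $1-\lambda(u)\le2m^{-6}$.
Convexity of $W$ then gives $\Phi(u)\le\rho(u)/|W'(u)|\le2m^{-6}\rho(u)$.
Thus the concave function $\widetilde G(t)=t+m^{-6}G(t)$ satisfies $\widetilde G\le3m^{-6}G$ between $M$ and $F_j$, for every short $j$.
The function $\psi$ associated with $\widetilde G$ in Lemma~\ref{lem:influence} has slope at most $\int_0^11/\widetilde G$. Hence
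\[
XB\le3m^{-6}M\int_0^1\frac{\mathrm dt}{\widetilde G(t)}.
\]
Split the integral at $t_0=\Phi(-R+m^{-6})\ge cm^{-6}(\eta m^{-6})^{20}$.
The part below $t_0$ is at most $m^6\int_0^{t_0}1/G=1$.
The part above is at most $\log(1/t_0)\le Cm$.
So $X\le Cm^{-5}$.

Next apply Lemma~\ref{lem:influence} to $\psi(t)=t\log(1/t)$. It gives
\[
\sum_ip_i\frac{\beta_i^2}{M+|\beta_i|}\le2M\log(1/M).
\]
Use the $2$-norm bound in~\eqref{eq:Ke} where $|\beta_i|\le M$, and the supremum bound elsewhere. Then
\[
\frac1B\sum_ip_i|\beta_i|\,|(Ke')_i|\le C\sqrt\tau\log(1/M).
\]
Here $\tau\le m^{-6}$ and $M\ge\tau G/R\ge c\tau(\eta\tau)^{20}/R$.
The right-hand side is therefore at most $C\sqrt\tau\,(m+\log(1/\tau))\le Cm^{-2}$.
This contradicts~\eqref{eq:star}.
Hence $1-\lambda>m^{-6}$ and $\Lambda\le m^7$.

\textbf{Step 3.}
Now $\Lambda\gamma$ is small, so $\beta_i^2\le3GD_i$ for short $i$.
By Cauchy--Schwarz and~\eqref{eq:Ke}, the right-hand side of~\eqref{eq:star} is at most $C\sqrt X$.
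\end{proof}

\subsection{The total loss}

\begin{proposition}\label{prop:loss}
We have
\[
\frac1B\Big(V-\sum_ip_iw_iL_i\Big)\ge\frac{XQ}{16}-4\eta_zX^2-Cm^{-3}Q .
\]
\end{proposition}

\begin{proof}
Call the left-hand side $\Sigma$.
By \eqref{eq:sum} and $K\ge0$,
\begin{equation}\label{eq:Sigma}
\Sigma\ge1+\frac1B\sum_jp_j\big(\Pi_j-w_j(D_j+\Pi_j)\big)+\frac1B\sum_{i,j}p_{ij}w_iI_{ij}.
\end{equation}

\textbf{Step 1.}
We compute the terms of the first sum.
For short $j$, define the following averages of $r$:
\[
w_j^+=2\int_0^1(1-t)r(a_jt)\dd t,\qquad
w_j^-=2\int_0^1t\,r(a_jt)\dd t,\qquad
\bar w_j=\frac{w_j^++w_j^-}2 .
\]
We have $|a_j|\le\gamma\zeta_j$, so $\Lambda^3|a_j|\le m^{-3}\zeta_j$ by Lemma~\ref{lem:short}.
By~\eqref{eq:regular}, each of the relations
\[
D_j\approx\tfrac12Ga_j^2,\qquad w_j\approx\bar w_j,\qquad\Pi_j\approx w_j^+D_j,\qquad
G\int_0^{a_j}t\,r(t)\dd t\approx w_j^-D_j
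\]
holds up to a factor $1+O(m^{-3}\zeta_j)$.
For long $j$, we have $(w_j-1)|\beta_j|\le2\delta G$, so $w_j=1+O(m^{-3})$ by Lemma~\ref{lem:long}.

Put $U=\sum_{\cS}p_jd_j\bar w_j$ and $U'=\sum_{\cS}p_jd_jw_j^-$.
Using~\eqref{eq:longj} and the identity
\[
w^+-\bar w(1+w^+)=\bar w(2-w^+)-\bar w-w^-,
\]
we find that the middle term of~\eqref{eq:Sigma} equals
\begin{equation}\label{eq:single}
\sum_{j\in\cS}p_jd_j\bar w_j(2-w_j^+)-U-U'-Y+O(m^{-3}Q).
\end{equation}

\textbf{Step 2.}
We bound the interactions.
For a sufficiently large $C$, define the nonnegative vectors
\[
u_j=(1-Cm^{-3}\zeta_j)\bar w_jd_j,\qquad v_j=(1-Cm^{-3}\zeta_j)w_j^-d_j\qquad(j\in\cS),
\]
extended by zero, and $y_j=d_j\mathbf 1_{\{j\notin\cS\}}$.
Apply Lemma~\ref{lem:chi}(1) when $i$ and $j$ are both short, and Lemma~\ref{lem:chi}(2) when exactly one is short.
If $j$ is the long one, first use $r\ge1$ and the symmetry of $\chi$.
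Since $\tau G=B$, the result is
\[
\frac{w_iI_{ij}}B\ge(1-\eta_z)u_iv_j+\frac45(y_iv_j+u_iy_j).
\]

For nonnegative vectors, $\sum_{i,j}p_{ij}u_iv_j=\|u\|_1\|v\|_1-\langle u,Kv\rangle$.
On $\cS$ we have $d_j\le a_j^2/\tau\le C\Lambda\gamma^2\zeta_j$.
So Lemma~\ref{lem:K} gives
\[
\langle u,Ku\rangle,\ \langle v,Kv\rangle\le Cm^{-6}Q,\qquad\langle y,Ky\rangle\le Y^2\le Q .
\]
By Cauchy--Schwarz, the three terms involving $K$ are $O(m^{-3}Q)$.
Also $UU'\le4X^2$.
The last term of~\eqref{eq:Sigma} is therefore at least
\begin{equation}\label{eq:double}
UU'+\tfrac45Y(U+U')-4\eta_zX^2-Cm^{-3}Q .
\end{equation}

\textbf{Step 3.}
For $0\le t\le1$ we have $t\zeta_j\le2-r(a_jt)\le\zeta_j$.
Hence $2-w_j^+\ge\zeta_j/3$ and $|\bar w_j-w_j^-|\le\zeta_j$.
It follows that the sum in~\eqref{eq:single} is at least $(Q-Y)/3$, and that $(U-U')^2\le Q-Y$.

Put $\bar U=(U+U')/2\in[X,2X]$, so that $(1-U)(1-U')=(1-\bar U)^2-(U-U')^2/4$.
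Combining \eqref{eq:Sigma}, \eqref{eq:single} and \eqref{eq:double} gives
\[
\Sigma\ge\Big[(1-\bar U)^2-Y\big(1-\tfrac85\bar U\big)\Big]+\frac{Q-Y}{12}-4\eta_zX^2-Cm^{-3}Q .
\]
It remains to show that the bracket is at least $XY/16$.
If $\bar U\le5/8$, then $Y\le1-X\le1-\bar U/2$ shows that it is at least $\bar U/10+\bar U^2/5\ge X/10$.
If $5/8\le\bar U\le3/4$, it is at least $1/16$.
If $\bar U\ge3/4$, it is at least $Y/5$.
\end{proof}

\subsection{The total gain}
For $x$ with $h(x)\ge1$, let $\bar\zeta(x)$ be the average of $\zeta_i$ over the pivotal elements of $x$. Put
\[
J=\int_{h\le H}(1-\bar\zeta)\dd\pi\ge0 .
\]

\begin{proposition}\label{prop:gain}
We have
\[
\sum_iw_ig_i\ge1-\varsigma+2\eps\alpha+J-Cm^{-6}Q .
\]
\end{proposition}

\begin{proof}
Since $w_i\ge2-\zeta_i$, the left-hand side is at least $\int\vartheta_h(2-\bar\zeta)\dd\pi$.
For $h\le H$, the integrand equals $1+(1-\bar\zeta)$.
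For $h>H$, the inequality $\zeta\le h^{-1/4}+h^{1/2}\zeta^3$ gives
\[
\vartheta_h(2-\bar\zeta)\ge1+2\eps+2h^{-1/4}-\bar\zeta\ge1+2\eps-H^{-1/2}\sum_{i\in x}\zeta_i^3 .
\]
For short $i$, \eqref{eq:pi} and Lemma~\ref{lem:short} give $\pi_i\le Cp_i$.
Also $\zeta_i^2\le a_i^2/\delta^2\le Cd_i/\delta^2$.
For long $i$ we use~\eqref{eq:longj}.
Altogether $\sum_i\pi_i\zeta_i^3\le C\delta^{-2}Q$, and $H^{-1/2}\delta^{-2}=m^{-6}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By~\eqref{eq:gain}, we have $V\sum_iw_ig_i\le\sum_ip_iw_iL_i$.
Insert Propositions~\ref{prop:loss} and~\ref{prop:gain}, and recall that $B\le V\le3B$.
Since $X\ge cm^{-2}$, the term $XQ$ absorbs the errors $Cm^{-3}Q$. We obtain
\begin{equation}\label{eq:final}
2\eps\alpha+J+\frac{XQ}{50}\le4\eta_zX^2+\varsigma\le5\eta .
\end{equation}
As $\eta=c_0\eps$, the quantities $\alpha$, $J$ and $\varsigma$ are all small.
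Hence, by~\eqref{eq:gain},
\begin{equation}\label{eq:half}
\frac12\le1-\varsigma-\alpha-J=\int_{h\le H}\bar\zeta\dd\pi\le\sum_i\zeta_ig_i
\le3Q+\frac1B\sum_ip_i\zeta_i|\beta_i|\,|(Ke')_i| .
\end{equation}

Suppose that $|z|>2$, so that $\eta_z=0$.
By~\eqref{eq:Ke}, the short elements contribute at most $C\sqrt Q$ to the last term of~\eqref{eq:half}.
By \eqref{eq:Ke} and \eqref{eq:longj}, the long elements contribute at most $CQ/\gamma$.
So $Q\ge c\gamma$, and~\eqref{eq:final} gives $\varsigma\ge cm^{-26}$.
This contradicts~\eqref{eq:varsigma}.

Suppose that $|z|\le2$.
Then $B\ge c$, and $\beta_i^2\le CD_i$ for all $i$ because $\rho$ is bounded.
So the right-hand side of~\eqref{eq:half} is at most $C\sqrt Q$, and $Q\ge c$.
Now~\eqref{eq:final} gives $cX\le4\eta X+\varsigma$.
For small $c_0$ this forces $\varsigma\ge cm^{-2}$, which again contradicts~\eqref{eq:varsigma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
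Apply Proposition~\ref{prop:main} with $m=m_0$.
By \eqref{eq:B}, \eqref{eq:VB} and \eqref{eq:omega},
\[
\Var_\mu(f)\le CR\,m_0^{60}\,\E_\mu h_f^{1/2+\eps}\le C\log^{61}(1/\eps)\,\E_\mu h_f^{1/2+\eps}.
\]
For the second assertion, take $\eps=1/(4+\log k)$, so that $h_f^\eps\le k^\eps\le e$.
\end{proof}

\section{Poincar\'e inequalities}\label{sec:poincare}

We pass from colorings to real functions by integrating over level sets.
The last part of the next corollary is a flow formulation in the spirit of the duality in~\cite{HW}.

\begin{corollary}[Log-concave measures]\label{cor:poincare}
Let $\mu$ be log-concave of rank $k$, let $1\le q<2$, and put
\[
C_q=C(2-q)^{-1/2}\log^{61}\frac8{2-q}.
\]
\begin{enumerate}
\item Every real $f$ satisfies $\|f-\mu(f)\|_{L^1(\mu)}\le C_q\,\E_\mu|\nabla f|_q$.
\item Let $\mathsf N_t$ be the Markov operator that deletes each element independently with probability $t$ and resamples from $\mu$ given the remaining ones. Then
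\[
\|f-\mathsf N_tf\|_{L^1(\mu)}\le C_q\,t^{1/q}\,\E_\mu|\nabla f|_q .
\]
\item Let $\mu(g)=0$ and $1/q+1/q'=1$. There is a field $v(x,i)$, defined for $i\in x\in\operatorname{supp}\mu$, such that
\[
\sum_{i\in x}v(x,i)=g(x),\qquad\|v(x,\cdot)\|_{\ell^{q'}}\le C_q\|g\|_\infty,
\]
and $\sum_{j\notin y}\mu(y\cup j)\,v(y\cup j,j)=0$ for every $(k-1)$-set $y$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $\eps=(2-q)/8$ and $\theta=1/2+\eps$.
For $s\in\mathbb R$, consider the coloring $f_s=\mathbf 1_{\{f>s\}}$.
Theorem~\ref{thm:main} gives
\[
\|f-\mu(f)\|_{L^1(\mu)}\le2\int\Var_\mu(f_s)\dd s\le2\mathsf C(\eps)\,\E_\mu\int h_{f_s}^\theta\dd s .
\]
Fix $x$, and order the numbers $|f(x)-f(x\setminus i)|$ as $\Delta_1\ge\Delta_2\ge\cdots$.
If $h_{f_s}(x)\ge l$, then $|s-f(x)|\le\Delta_l$. Therefore
\[
\int h_{f_s}(x)^\theta\dd s\le2\sum_l\Delta_l\big(l^\theta-(l-1)^\theta\big)\le2\sum_l\Delta_l\,l^{\theta-1}\le2\eps^{-1/2}|\nabla f|_q(x).
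\]
The last step is H\"older's inequality, with $q'\ge2$ and $(1-\theta)q'\ge1+2\eps$.
This proves (1).

For (2), let $y$ be the set of remaining elements.
Given $y$, the law of $x\setminus y$ is an iterated link of $\mu$.
Applying (1) to it gives
\[
\|f-\mathsf N_tf\|_{L^1(\mu)}\le\E\big|f(x)-\E[f(x)\mid y]\big|
\le C_q\,\E\Big(\sum_{i\in x\setminus y}|f(x)-f(x\setminus i)|^q\Big)^{1/q}.
\]
Now apply Jensen's inequality to the average over $y$ given $x$.

For (3), regard the gradients $(f(x)-f(x\setminus i))_{i\in x}$ as a subspace of $L^1(\mu;\ell^q)$.
By (1), the map $\nabla f\mapsto\mu(fg)$ is well defined on this subspace and has norm at most $C_q\|g\|_\infty$.
The Hahn--Banach theorem represents it by a field $v$ with the stated bound.
Testing with the indicator of a single set of size $k$ or $k-1$ gives the two identities.
\end{proof}

\begin{corollary}[Matroids and down-up walks]\label{cor:matroids}
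Let $\mu$ be log-concave, let $A\subset\operatorname{supp}\mu$, and let $0<\eps\le1/4$.
Let $\deg_A(x)$ count the sets in $\operatorname{supp}\mu\setminus A$ that differ from $x$ by one exchange.
Let $\Gamma_A(x)$ be $k$ times the probability that one step of the down-up walk from $x$ changes $\mathbf 1_A$. Then
\[
\frac{\mu(A)(1-\mu(A))}{\mathsf C(\eps)}\le
\min\Big\{\E_\mu\big[\mathbf 1_A\deg_A^{1/2+\eps}\big],\ 2\,\E_\mu\Gamma_A^{1/2+\eps}\Big\}.
\]
This applies in particular to the uniform measure on the bases of a matroid.
\end{corollary}

\begin{proof}
We extend $f=\mathbf 1_A$ to $(k-1)$-sets in two ways.
First, put $f(y)=1$ exactly when every set in $\operatorname{supp}\mu$ containing $y$ lies in $A$.
Then $h_f\le\mathbf 1_A\deg_A$ on $\operatorname{supp}\mu$.
Second, let $f(y)$ be a most likely value of $\mathbf 1_A(x)$ given $y\subset x$.
Each pivotal element then contributes at least $1/2$ to $\Gamma_A$, so $h_f\le2\Gamma_A$.
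Apply Theorem~\ref{thm:main} to both colorings.
The basis generating polynomial of a matroid is log-concave by~\cite{AOV}.
\end{proof}

\begin{corollary}[Random-cluster measures]\label{cor:fk}
Let $\phi$ be a random-cluster measure with $0<\mathfrak q\le1$, or the measure proportional to $\prod_{e\in\omega}u_e$ on the independent sets of a matroid.
For $1\le q<2$ and $f:2^E\to\mathbb R$,
\[
\|f-\phi(f)\|_{L^1(\phi)}\le C_q\,\E_\phi\Big(\sum_{e\in\omega}|f(\omega)-f(\omega\setminus e)|^q\Big)^{1/q}.
\]
\end{corollary}

\begin{proof}
Let $n=|E|$.
Br\"and\'en and Huh~\cite[Theorem~4.10]{BH} proved that
\[
\sum_{\omega\subset E}\mathfrak q^{-\operatorname{rk}(\omega)}u_0^{n-|\omega|}\prod_{e\in\omega}u_e
\]
is Lorentzian for $0<\mathfrak q\le1$.
Replace each power $u_0^l$ by the average of the squarefree monomials of degree $l$ in $n$ new variables.
This polarization preserves the Lorentzian property, and Lorentzian polynomials are log-concave~\cite[Proposition~3.1 and Theorem~2.30]{BH}.

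We thus obtain a log-concave measure of rank $n$ on a ground set of size $2n$, under which $x\cap E$ has law $\phi$.
Apply Corollary~\ref{cor:poincare}(1) to $x\mapsto f(x\cap E)$, viewed on the sets of sizes $n$ and $n-1$.
The new elements contribute nothing to the gradient.
For independent sets, replace $u_e$ by $\mathfrak qu_e$ and let $\mathfrak q\to0$.
\end{proof}

Finally, we check that the critical exponents cannot be crossed.
The cube $\{-1,1\}^N$ is the set of bases of the partition matroid with $N$ parts of size two.
For odd $N$, let $A$ be the majority set, and take the first coloring in the proof of Corollary~\ref{cor:matroids}.
Then $h_f=(N+1)/2$ on a set of measure $O(N^{-1/2})$, and $h_f=0$ elsewhere.
So $\Var(f)=1/4$, whereas $\E h_f^\theta=O(N^{\theta-1/2})$.
Since $|\nabla f|_q=h_f^{1/q}$, no dimension-free inequality holds for $\theta<1/2$ or for $q>2$.

\end{document}
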